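\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Positive sectional curvature on $S^2 \times S^5$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that $S^2 \times S^5$ and $S^2 \times \mathbb{RP}^5$ carry metrics of positive sectional curvature. We regard $S^2 \times S^5$ as the sphere bundle of a trivial vector bundle of rank $6$ over $S^2$. On this bundle we write down an explicit connection for which a differential inequality of Tapp holds strictly. Shrinking the fibers then produces positive curvature. All calculations are done by hand.
\end{abstract}
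\maketitle

\section{Introduction}

Which products of spheres admit metrics of positive sectional curvature? For $S^2 \times S^2$, this question goes back to Hopf. It was answered by Brendle and Hung \cite{Brendle-Hung}, who obtained such a metric from a third order perturbation of a Cheeger deformation of the product metric. Several further examples followed. Guo, Fang, and Lu treated $S^2 \times S^3$ and $S^3 \times S^3$ (see \cite{Guo-Fang-Lu-1}, \cite{Guo-Fang-Lu-2}). Positive curvature is now also known on $S^n \times S^n$ for $2 \leq n \leq 7$ (see \cite{Li-Petersen} and the account in \cite{Liu-Xu}), on $S^6 \times S^7$ \cite{S6xS7}, on $S^{15} \times S^{15}$ \cite{Li-Petersen-Wulle}, and on $S^2 \times S^3 \times S^2$ \cite{Liu-Xu}.

In each product of two spheres on this list, the dimensions of the factors differ by at most one, and a simple compact Lie group acts transitively on both factors. Neither property holds for the manifold in our main theorem.

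\begin{theorem}
\label{main.theorem}
The manifold $S^2 \times S^5$ carries a Riemannian metric of positive sectional curvature. The metric can be chosen so that the map $(p,q) \mapsto (p,-q)$ is an isometry and the projection to the first factor is a Riemannian submersion onto a metric which is arbitrarily close to the round one.
\end{theorem}

\begin{corollary}
The manifold $S^2 \times \mathbb{RP}^5$ carries a Riemannian metric of positive sectional curvature.
\end{corollary}

A part of the proof also yields the theorem of Brendle and Hung (see Remark \ref{rank.three}). We do not settle the question for general products $S^m \times S^n$.

Our starting point is a criterion of Tapp \cite{Tapp}, which extends work of Strake and Walschap \cite{Strake-Walschap} and of Chaves, Derdzi\'nski, and Rigas \cite{Chaves-Derdzinski-Rigas}. Over a surface with Gauss curvature $K>0$, it says that the sphere bundle of a vector bundle $E$ admits positive curvature if
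\[F^2 - K^{-1} \, (F')^2 + k'' > 0\]
on non-zero decomposable elements of $\Lambda^2 E$. Here $F$ is the curvature of a connection, $k$ is a field of quadratic forms which we may choose freely, and the primes are derivatives along geodesics in the base (see Proposition \ref{criterion}).

We take $E = (TS^2 \oplus \mathbb{R}) \oplus (TS^2 \oplus \mathbb{R})$. Two ingredients come from earlier work. First, we use a base metric for which the angular momentum of a geodesic drifts slowly according to Euler's equations. The idea of using this drift to supply curvature where a height function vanishes is due to Fang and Wu \cite{Fang-Wu}. Second, on one copy of $TS^2 \oplus \mathbb{R}$ we use a connection of the type considered by Liu and Xu \cite[Section 2.3]{Liu-Xu}, who build on work of Jiang \cite{Jiang}.

The new step is to couple the two copies of $TS^2 \oplus \mathbb{R}$. We do this so that, after the $15$ components of a bivector have been weighted by suitable powers of a small parameter, the problem becomes triangular. We split the components into eight groups. For each group we find a quadratic form which controls that group, up to errors involving only later groups (see Propositions \ref{first.estimate} and \ref{remaining.estimates}). Two cross terms do not fit this pattern. Both are negligible because of the Pl\"ucker relations (see Lemma \ref{Pluecker}).

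\section{A criterion for positive curvature}
\label{framework}

Let $(\Sigma,g)$ be a closed oriented surface with Gauss curvature $K>0$, and let $J$ be the rotation by $\frac{\pi}{2}$ in $T\Sigma$. Let $E \to \Sigma$ be a Euclidean vector bundle of rank at least $3$ with a metric connection $\nabla$. We identify $a \wedge b \in \Lambda^2 E$ with the skew-symmetric map $c \mapsto \langle a,c \rangle \, b - \langle b,c \rangle \, a$. For $B \in \Lambda^2 E$, we write
\[B(a,b) = \langle B,a \wedge b \rangle = \langle Ba,b \rangle.\]
We say that $B$ is decomposable if it has the form $a \wedge b$.

Let $\mathcal{N}$ be the set of pairs $(X,B)$, where $X \in T_p \Sigma$ is a unit vector and $B \in \Lambda^2 E_p$. We always write $Y = JX$. There is a flow on $\mathcal{N}$ which moves $X$ by the geodesic flow and $B$ by parallel transport. A prime denotes differentiation along this flow. We define $F: \mathcal{N} \to \mathbb{R}$ by
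\[F = \langle R^\nabla(X,Y),B \rangle,\]
where $R^\nabla(X,Y) = [\nabla_X,\nabla_Y] - \nabla_{[X,Y]}$. By a \emph{test form} we mean a smooth function on $\Lambda^2 E$ which is a quadratic form on each fiber. We regard a test form as a function on $\mathcal{N}$ which does not depend on the direction of $X$.

\begin{proposition}[Tapp \cite{Tapp}]
\label{criterion}
Suppose that $k$ is a test form such that
\begin{equation}
\label{Tapp.inequality}
F^2 - K^{-1} \, (F')^2 + k'' > 0
\end{equation}
at each point $(X,B) \in \mathcal{N}$ for which $B$ is decomposable and non-zero. Then the unit sphere bundle $S(E)$ has a metric of positive sectional curvature which is invariant under $q \mapsto -q$ and for which $S(E) \to (\Sigma,g)$ is a Riemannian submersion.
\end{proposition}

Since our normalization differs from that of \cite{Tapp}, we include a proof in Appendix \ref{proof.of.criterion}. We will verify (\ref{Tapp.inequality}) by means of the following elementary lemma. For a vector $x = (x_0,\hdots,x_l)$ in an orthogonal sum of Euclidean spaces, we put $x_{>j} = (x_{j+1},\hdots,x_l)$, with the convention that $x_{>l} = 0$.

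\begin{lemma}
\label{triangular}
Given $c,C>0$ and an integer $l \geq 1$, there are positive numbers $\lambda_1,\hdots,\lambda_l$ and $\delta_*$ with the following property. If $0 \leq \delta \leq \delta_*$, if $x \neq 0$, and if $Q_0,\hdots,Q_l$ are real numbers satisfying
\begin{equation}
\label{triangular.inequality}
Q_j \geq c \, |x_j|^2 - C \, |x| \, |x_{>j}| - C \, \delta \, |x|^2
\end{equation}
for $0 \leq j \leq l$, then $Q_0 + \sum_{j=1}^l \lambda_j Q_j > 0$.
\end{lemma}

\textbf{Proof.}
Let $S_j = Q_0 + \sum_{i=1}^j \lambda_i Q_i$. We choose the numbers $\lambda_j$ inductively so that
\begin{equation}
\label{induction}
S_j \geq c_j \, |x|^2 - C_j \, |x_{>j}|^2 - C_j \, \delta \, |x|^2,
\end{equation}
where $c_j,C_j>0$ depend only on $c$, $C$, and $j$. For $j=0$, this follows from (\ref{triangular.inequality}) and Young's inequality. If (\ref{induction}) holds for some $j<l$, we put $\lambda_{j+1} = C_j/c$. Then
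\begin{align*}
S_{j+1}
&\geq c_j \, |x|^2 - C_j \, |x_{>j+1}|^2 - \lambda_{j+1} C \, |x| \, |x_{>j+1}| \\
&- (C_j + \lambda_{j+1} C) \, \delta \, |x|^2,
\end{align*}
and Young's inequality gives (\ref{induction}) for $j+1$. For $j=l$, we obtain $S_l \geq (c_l - C_l \delta) \, |x|^2$. This proves Lemma \ref{triangular}. \\

\section{The metric on the base}
\label{base}

We view $S^2$ as the unit sphere in $\mathbb{R}^3$, oriented so that $J = p \times (\cdot)$ for the round metric. We represent a covector at $p$ by a vector $\zeta \in p^\perp$, and we denote by $A = p \times \zeta$ its angular momentum. Let
\[P(A) = \frac{1}{2} \, A_1^2 + A_3 \, (A_1+A_2).\]
For small $\delta \geq 0$, let $g$ be the metric on $S^2$ whose dual metric is
\[|\zeta|_g^2 = |A|^2 + 2\delta \, P(A).\]
This metric depends smoothly on $\delta$ and is round for $\delta=0$. In particular, $K>0$ for small $\delta$.

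The map $A$ is the moment map of the rotation group. Hence, Hamilton's equations for $\frac{1}{2} \, |\zeta|_g^2$ read $p' = \Omega \times p$ and $\zeta' = \Omega \times \zeta$, where $\Omega = A + \delta \, \nabla P(A)$. Along a geodesic, we therefore have
\begin{equation}
\label{Euler}
A' = \delta \, W(A),
\end{equation}
where the vector field $W = \nabla P \times A$ has components
\begin{align*}
W_1 &= A_3^2 - (A_1+A_2) \, A_2, \\
W_2 &= (A_1+A_2) \, A_1 - (A_1+A_3) \, A_3, \\
W_3 &= A_1 A_2 + A_3 \, (A_2-A_1).
\end{align*}
We write $W^2 f = W(W(f))$ for the second derivative of a function $f$ along $W$.

\begin{lemma}
\label{drift}
There are a linear function $L: \mathbb{R}^3 \to \mathbb{R}$ and a constant $\Lambda \geq 1$ such that $\Lambda \, A_3^2 + W^2(A_3 L) \geq 2$ on the unit sphere.
\end{lemma}

\textbf{Proof.}
On the circle $\{|A|=1, \, A_3=0\}$, we have $W^2(A_3^2) = 2 A_1^2 A_2^2$. This is positive except at the four points $(\pm 1,0,0)$ and $(0,\pm 1,0)$. At these points, $A_3 = W_3 = 0$ and
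\[W^2(A_3) = W_1 A_2 + A_1 W_2 = A_1^3 - A_2^3.\]
Thus, $W^2(A_3 \, (A_1-A_2)) = 1$ at all four points. By compactness, the function $W^2(A_3 \, (A_1-A_2+aA_3))$ is positive on the circle if the constant $a$ is large. We take $L$ to be a multiple of $A_1-A_2+aA_3$ such that $W^2(A_3 L) \geq 3$ on the circle. A second application of compactness gives $\Lambda$. This proves Lemma \ref{drift}. \\

We fix $L$ and $\Lambda$ once and for all. For a tangent vector $Z$, let $A(Z)$ be the angular momentum of the covector $g(Z,\cdot)$. We define two one-forms on $S^2$ by
\[\beta(Z) = A_3(Z), \qquad \sigma(Z) = L(A(Z)).\]
If $\alpha$ is a one-form, we also write $\alpha$ for the function $\alpha(X)$ on the unit tangent bundle, and we put $\alpha^\perp = \alpha(Y)$. The vector field dual to $\alpha$ is then $\alpha^\sharp = \alpha \, X + \alpha^\perp \, Y$.

For a unit vector $X$, we have $|A(X)| = 1 + O(\delta)$. Consequently, (\ref{Euler}) and Lemma \ref{drift} imply
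\begin{equation}
\label{key.inequality}
\Lambda \, \beta^2 + \delta^{-2} \, (\beta\sigma)'' \geq 1
\end{equation}
if $\delta>0$ is sufficiently small. From now on, we assume that this is the case.

\section{Formulae for the connection}
\label{connection}

Let
\[E = T_0 \oplus \mathbb{R} e \oplus T_1 \oplus \mathbb{R} n,\]
where $T_0$ and $T_1$ are copies of $(TS^2,g)$, $e$ and $n$ are unit sections of trivial line bundles, and the sum is orthogonal. Since $TS^2 \oplus \mathbb{R}$ is trivial, $E$ is a trivial Euclidean bundle of rank $6$. We put $E_1 = T_1 \oplus \mathbb{R} n$. For $Z \in TS^2$, we denote by $Z_0$ and $Z_1$ the corresponding elements of $T_0$ and $T_1$. The bivector $J_0 = X_0 \wedge Y_0$ does not depend on the unit vector $X$.

Let $\bar{\nabla}$ be the connection on $E$ which is the Levi-Civita connection on $T_0$ and $T_1$ and makes $e$ and $n$ parallel. We put
\[t = \delta^3, \qquad \tau = \frac{1}{2} + t^6 \, p_3,\]
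where $p_3$ is the third coordinate function on $S^2$. Our connection is $\nabla = \bar{\nabla} + \Theta$, where
\begin{equation}
\label{definition.of.Theta}
\Theta(Z) = t \, \beta(Z) \, J_0 + t \, e \wedge \big ( (JZ)_0 + (JZ)_1 \big ) + \tau \, Z_1 \wedge n.
\end{equation}
Along a geodesic with unit tangent vector $X$, the orthonormal frame $X_0$, $Y_0$, $e$, $X_1$, $Y_1$, $n$ is $\bar{\nabla}$-parallel. Therefore,
\begin{equation}
\label{frame}
\begin{aligned}
\nabla_X X_0 &= t\beta \, Y_0, & \nabla_X X_1 &= \tau \, n, \\
\nabla_X Y_0 &= -t\beta \, X_0 - t \, e, \qquad & \nabla_X Y_1 &= -t \, e, \\
\nabla_X e &= t \, (Y_0+Y_1), & \nabla_X n &= -\tau \, X_1.
\end{aligned}
\end{equation}
We introduce weighted components of $B$. There are seven real components
\begin{align*}
h &= B(X_0,Y_0), & w &= t \, B(e,X_0), & m &= t^6 \, B(X_1,n), \\
v &= t^2 \, B(e,Y_0), & u &= t^2 \, B(e,Y_1), \\
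y &= t^2 \, B(Y_1,X_0), & z &= t^2 \, B(Y_1,Y_0)
\end{align*}
and four complex components
\begin{align*}
\mu &= B(Y_1,X_1+in), & \nu &= t \, B(e,X_1+in), \\
\eta &= t^2 \, B(Y_0,X_1+in), & \xi &= t^3 \, B(X_0,X_1+in),
\end{align*}
where $B$ is extended complex bilinearly. We arrange them in the groups
\begin{gather*}
x_0 = (h,\mu,m), \quad x_1 = \nu, \quad x_2 = \eta, \quad x_3 = \xi, \\
x_4 = u, \quad x_5 = w, \quad x_6 = (y,z), \quad x_7 = v.
\end{gather*}
The vector $x = (x_0,\hdots,x_7) \in \mathbb{R}^{15}$ vanishes only if $B=0$.

\begin{lemma}
\label{transport}
We have $m'=0$ and
\begin{align*}
h' &= w, & \mu' &= -i\tau\mu - \nu, \\
w' &= y + \beta v - t^2 h, & \nu' &= -i\tau\nu + \eta + t^2 \mu, \\
v' &= tz - t^2 \beta w, & \eta' &= -i\tau\eta - \beta\xi - t^2 \nu, \\
u' &= -tz, & \xi' &= -i\tau\xi + t^2 \beta\eta, \\
y' &= t\beta z - t^2 w, & z' &= t \, (u-v-\beta y).
\end{align*}
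\end{lemma}

\textbf{Proof.}
Since $B$ is parallel along the geodesic, any two vectors $a,b$ of the frame satisfy $B(a,b)' = B(\nabla_X a,b) + B(a,\nabla_X b)$. We insert (\ref{frame}), noting that $\nabla_X (X_1+in) = -i\tau \, (X_1+in)$, and multiply by the weights. \\

\begin{lemma}
\label{Pluecker}
If $B$ is decomposable, then
\[yv = t \, wz - t^2 \, hu, \qquad hm = t \im(\bar{\xi} \eta).\]
\end{lemma}

\textbf{Proof.}
A decomposable bivector satisfies
\[B(a,b) \, B(c,d) - B(a,c) \, B(b,d) + B(a,d) \, B(b,c) = 0.\]
For the first identity, we take $(a,b,c,d) = (X_0,Y_0,e,Y_1)$ and multiply by $t^4$. For the second, we take $(a,b,c,d) = (X_0,Y_0,X_1,n)$ and multiply by $t^6$. \\

We next fix a convention for error terms. We identify the unit tangent bundles for different values of $\delta$ by radial projection. The symbol $\mathcal{O}(\delta^j)$ stands for $\delta^j$ times a linear or quadratic form in $x$ whose coefficients are smooth functions of $(\delta,X)$, up to and including $\delta=0$. The geodesic flow and the coefficients in Lemma \ref{transport} are smooth in this sense. Hence, \emph{the derivative of an $\mathcal{O}(\delta^j)$ term is again an $\mathcal{O}(\delta^j)$ term.} The functions $K-1$, $\tau-\frac{1}{2}$, $\beta'$, $\beta''$, and $dp_3(Y)-\beta$ all vanish for $\delta=0$, so each of them is $\delta$ times a smooth function. For the last one, this holds because $Y = p \times X = A(X)$ on the round sphere.

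\begin{lemma}
\label{curvature}
We have
\[F = -h + \frac{3}{4} \re \mu - \beta m - y - \beta v - \im \nu - \re \eta + \mathcal{O}(\delta).\]
\end{lemma}

\textbf{Proof.}
The coefficients $\beta$ and $\tau$ are the only parts of (\ref{definition.of.Theta}) which are not $\bar{\nabla}$-parallel. Thus,
\begin{align*}
R^\nabla(X,Y)
&= -K \, (X_0 \wedge Y_0 + X_1 \wedge Y_1) + t \, d\beta(X,Y) \, X_0 \wedge Y_0 \\
&+ \big ( d\tau(X) \, Y_1 - d\tau(Y) \, X_1 \big ) \wedge n + [\Theta(X),\Theta(Y)].
\end{align*}
For vectors $a,b$ of the frame, we have $\langle [\Theta(X),a \wedge b],B \rangle = B(a,b)'$. Since
\[\Theta(Y) = t\beta^\perp \, X_0 \wedge Y_0 - t \, e \wedge (X_0+X_1) + \tau \, Y_1 \wedge n,\]
it follows that
\begin{align*}
F
&= -Kh + K \re \mu + t \, d\beta(X,Y) \, h + t^6 \, dp_3(X) \im \mu - dp_3(Y) \, m \\
&+ t\beta^\perp h' - w' - \re \nu' + \tau \im \mu'.
\end{align*}
By Lemma \ref{transport}, we have $w' = y+\beta v$, $\re \nu' = \frac{1}{2} \im \nu + \re \eta$, and $\im \mu' = -\frac{1}{2} \re \mu - \im \nu$, in each case up to $\mathcal{O}(\delta)$. Substituting these expressions proves Lemma \ref{curvature}. \\

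\section{Eight test forms}
\label{test.forms}

We begin by listing some quantities which are linear in $B$ and independent of $X$. The functions $h$ and $\re \mu = -B(X_1,Y_1)$ have this property. For each one-form $\alpha$ on $S^2$, so do the functions
\begin{align*}
v_\alpha &= t^2 \, B(e,(J\alpha^\sharp)_0) = \alpha v - t\alpha^\perp w, \\
m_\alpha &= t^6 \, B((\alpha^\sharp)_1,n) = \alpha m + t^6 \alpha^\perp \im \mu.
\end{align*}
We also use the following covectors on $E_1$. We record such a covector by its values on $X_1+in$ and $Y_1$, which identifies $E_1^*$ isometrically with $\mathbb{C} \oplus \mathbb{R}$:
\begin{align*}
N &= t \, B(e,\cdot)|_{E_1} = (\nu, \, t^{-1} u), \\
\Xi_\alpha &= t^3 \, B((\alpha^\sharp)_0,\cdot)|_{E_1} = \big ( \alpha\xi + t\alpha^\perp \eta, \, -t \, (\alpha y + \alpha^\perp z) \big ).
\end{align*}
Finally, for $j=0,1$, we consider the covector $V_j(Z) = t \, B(e,Z_j)$ on $TS^2$. In the basis $X,Y$, we have
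\[V_0 = (w, \, t^{-1} v), \qquad V_1 = (\re \nu, \, t^{-1} u).\]
Let $f = h + m_\beta$ and $\varphi = \frac{3}{4} \re \mu$. We define
\begin{align*}
k_0 &= -8 f\varphi + \varphi^2 + \Lambda^{-1} \delta^{-2} \, m_\beta m_\sigma, \\
k_1 &= \big | B|_{\Lambda^2 E_1} \big |^2 = |\mu|^2 + t^{-12} m^2, \\
k_2 &= |N|^2 = |\nu|^2 + t^{-2} u^2, \\
k_3 &= -\Lambda \, \langle N,\Xi_\beta \rangle + \delta^{-2} \, \langle \Xi_\beta,\Xi_\sigma \rangle, \\
k_4 &= \langle V_0,V_1 \rangle = w \re \nu + t^{-2} uv, \\
k_5 &= h^2, \\
k_6 &= |V_0|^2 = w^2 + t^{-2} v^2, \\
k_7 &= \Lambda \, h v_\beta + \delta^{-2} \, v_\beta v_\sigma.
\end{align*}
By construction, $k_0,\hdots,k_7$ are test forms. In the remainder of this section, $B$ is decomposable and $C$ denotes a constant which is independent of $\delta$, $X$, and $B$.

\begin{proposition}
\label{first.estimate}
We have
\begin{align*}
F^2 - K^{-1} \, (F')^2 + k_0''
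&\geq h^2 + \frac{1}{8} \, |\mu|^2 + \Lambda^{-1} m^2 \\
&- C \, |x| \, |x_{>0}| - C \, \delta \, |x|^2.
\end{align*}
\end{proposition}

\textbf{Proof.}
In this proof, we write $\equiv$ between two linear forms if they differ by at most $C \, (|x_{>0}| + \delta \, |x|)$, and between two quadratic forms if they differ by at most $C \, |x| \, (|x_{>0}| + \delta \, |x|)$. By Lemma \ref{transport}, the derivative of each component of $x_{>0}$ is $\equiv 0$. Moreover, $f = h + \beta m + \mathcal{O}(t)$. Lemma \ref{transport} and Lemma \ref{curvature} therefore give
\[F \equiv \varphi - f, \qquad F' \equiv \varphi' \equiv \frac{3}{8} \im \mu, \qquad \varphi'' \equiv -\frac{1}{4} \, \varphi, \qquad f' \equiv f'' \equiv 0.\]
Consequently,
\begin{align*}
F^2 - K^{-1} \, (F')^2 &\equiv f^2 - 2f\varphi + \varphi^2 - (\varphi')^2, \\
(-8f\varphi + \varphi^2)'' &\equiv 2f\varphi + 2 \, (\varphi')^2 - \frac{1}{2} \, \varphi^2.
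\end{align*}
Next, $m_\beta m_\sigma = \beta\sigma \, m^2 + \mathcal{O}(t)$. Since $m'=0$ and $\delta^{-2} t = \delta$, we obtain
\[\delta^{-2} \, (m_\beta m_\sigma)'' \equiv \delta^{-2} \, (\beta\sigma)'' \, m^2.\]
Lemma \ref{Pluecker} shows that $hm \equiv 0$, so that $f^2 \equiv h^2 + \beta^2 m^2$. Adding these relations, we find
\begin{align*}
F^2 - K^{-1} \, (F')^2 + k_0''
&\equiv h^2 + \frac{9}{32} \, (\re \mu)^2 + \frac{9}{64} \, (\im \mu)^2 \\
&+ \Lambda^{-1} \big ( \Lambda \beta^2 + \delta^{-2} (\beta\sigma)'' \big ) \, m^2.
\end{align*}
In view of (\ref{key.inequality}), this proves Proposition \ref{first.estimate}. \\

\begin{proposition}
\label{remaining.estimates}
For $1 \leq j \leq 7$, we have
\[k_j'' \geq |x_j|^2 - C \, |x| \, |x_{>j}| - C \, \delta \, |x|^2.\]
\end{proposition}

\textbf{Proof.}
We first collect some consequences of Lemma \ref{transport}. The terms involving $\tau$ cancel when we differentiate a Hermitian product of two of the variables $\mu,\nu,\eta,\xi$. The derivatives of $u$, $v$, $y$, $z$, and $|\xi|^2$ are $\mathcal{O}(t)$. Furthermore,
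\begin{equation}
\label{derivatives}
\begin{aligned}
w' &= y + \beta v + \mathcal{O}(\delta), \quad & w'' &= \mathcal{O}(\delta), \\
t^{-1} u' &= -z, & t^{-2} u'' &= -u+v+\beta y, \\
t^{-1} v' &= z + \mathcal{O}(\delta), & t^{-2} v'' &= u - (1+\beta^2) \, v - 2\beta y + \mathcal{O}(\delta).
\end{aligned}
\end{equation}
We now treat the seven forms in turn.

\textit{The form $k_1$.} Since $m'=0$, we have $k_1' = -2 \re(\bar{\mu}\nu)$. Hence
\[k_1'' = 2 \, |\nu|^2 - 2 \re(\bar{\mu}\eta) + \mathcal{O}(\delta).\]
The second term contains the factor $\eta = x_2$.

\textit{The form $k_2$.} We have $(|\nu|^2)' = 2 \re(\bar{\nu}\eta) + \mathcal{O}(t)$. Using (\ref{derivatives}), we obtain
\[k_2'' = 2 \, |\eta|^2 - 2\beta \re(\bar{\nu}\xi) + 2z^2 + 2u \, (-u+v+\beta y) + \mathcal{O}(\delta).\]
The second, third, and fourth terms contain the factors $\xi$, $z$, and $u$, respectively. These are components of $x_{>2}$.

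\textit{The form $k_3$.} By definition,
\begin{align*}
\langle N,\Xi_\beta \rangle &= \beta \re(\bar{\nu}\xi) - \beta \, uy - \beta^\perp uz + \mathcal{O}(t), \\
\langle \Xi_\beta,\Xi_\sigma \rangle &= \beta\sigma \, |\xi|^2 + \mathcal{O}(t).
\end{align*}
We have $(\bar{\nu}\xi)' = \bar{\eta}\xi + \mathcal{O}(t)$ and $(\bar{\eta}\xi)' = -\beta \, |\xi|^2 + \mathcal{O}(t)$. Terms in which $\beta$ is differentiated in the first line are $\mathcal{O}(\delta)$. Since $\delta^{-2} t = \delta$, it follows that
\[k_3'' = \big ( \Lambda\beta^2 + \delta^{-2} (\beta\sigma)'' \big ) \, |\xi|^2 + \Lambda \, (\beta^\perp)'' \, uz + \mathcal{O}(\delta).\]
By (\ref{key.inequality}), the first term is at least $|\xi|^2$. The second term is bounded by $C \, |x_{>3}|^2$.

\textit{The form $k_4$.} By (\ref{derivatives}), we have
\begin{align*}
k_4''
&= u^2 - u \, \big ( (1+\beta^2) \, v + 2\beta y \big ) - 2z^2 + v \, (-u+v+\beta y) \\
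&+ 2 \, (y+\beta v) \re \nu' + w \re \nu'' + \mathcal{O}(\delta).
\end{align*}
Here $|\nu'| + |\nu''| \leq C \, |x|$. Apart from $u^2$ and the error term, each term contains one of the factors $w,y,z,v$. These are the components of $x_{>4}$.

\textit{The form $k_5$.} We have
\[k_5'' = 2w^2 + 2h \, (y+\beta v) + \mathcal{O}(\delta),\]
and $y$ and $v$ are components of $x_{>5}$.

\textit{The form $k_6$.} Using (\ref{derivatives}), we compute
\begin{align*}
k_6''
&= 2 \, (y+\beta v)^2 + 2z^2 + 2v \, \big ( u - (1+\beta^2) \, v - 2\beta y \big ) + \mathcal{O}(\delta) \\
&= 2y^2 + 2z^2 + 2v \, (u-v) + \mathcal{O}(\delta).
\end{align*}
The third term contains the factor $v = x_7$.

\textit{The form $k_7$.} We have $v_\beta = \beta v + \mathcal{O}(t)$, so $v_\beta' = \mathcal{O}(\delta)$. Since $h''=w'$, this gives $(hv_\beta)'' = \beta v \, (y+\beta v) + \mathcal{O}(\delta)$. Moreover, $v_\beta v_\sigma = \beta\sigma \, v^2 + \mathcal{O}(t)$ and $v' = \mathcal{O}(t)$. Therefore,
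\[k_7'' = \big ( \Lambda\beta^2 + \delta^{-2} (\beta\sigma)'' \big ) \, v^2 + \Lambda\beta \, yv + \mathcal{O}(\delta).\]
By Lemma \ref{Pluecker}, $|yv| \leq C \, t \, |x|^2$. Using (\ref{key.inequality}), we conclude that $k_7'' \geq v^2 - C \, \delta \, |x|^2$. This proves Proposition \ref{remaining.estimates}. \\

\section{Proof of the main theorem}

Let $Q_0 = F^2 - K^{-1} \, (F')^2 + k_0''$, and let $Q_j = k_j''$ for $1 \leq j \leq 7$. By Proposition \ref{first.estimate} and Proposition \ref{remaining.estimates}, the inequalities (\ref{triangular.inequality}) hold for every decomposable $B$, with constants $c$ and $C$ that do not depend on $\delta$. Let $\lambda_1,\hdots,\lambda_7$ and $\delta_*$ be the numbers given by Lemma \ref{triangular}. We fix a sufficiently small $\delta \in (0,\delta_*]$ and put
\[k = k_0 + \sum_{j=1}^7 \lambda_j \, k_j.\]
Then $k$ is a test form, and (\ref{Tapp.inequality}) holds for every non-zero decomposable $B$. By Proposition \ref{criterion}, $S(E)$ has a metric of positive sectional curvature which is invariant under $q \mapsto -q$ and for which the projection to $(S^2,g)$ is a Riemannian submersion. A global orthonormal frame of $E$ identifies $S(E)$ with $S^2 \times S^5$. This identification respects the projection and the antipodal map on the fibers. Finally, $g$ converges smoothly to the round metric as $\delta \to 0$. This proves Theorem \ref{main.theorem}. Passing to the quotient by the antipodal map gives a positively curved metric on $S^2 \times \mathbb{RP}^5$.

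\begin{remark}
\label{rank.three}
The same argument applies to the rank $3$ bundle $T_0 \oplus \mathbb{R} e$ with $\Theta(Z) = t \, \beta(Z) \, J_0 + t \, e \wedge (JZ)_0$. In this case, only the components $h,w,v$ occur. They satisfy $h'=w$, $w' = \beta v - t^2 h$, and $v' = -t^2 \beta w$, and we have $F = -h-\beta v + \mathcal{O}(\delta)$. Lemma \ref{triangular} applies with $x = (h,w,v)$, $Q_0 = F^2 - K^{-1} \, (F')^2$, $Q_1 = k_5''$, and $Q_2 = k_7''$. This recovers the existence of a positively curved metric on $S^2 \times S^2$, which was first proved in \cite{Brendle-Hung}.
\end{remark}

\appendix

\section{The curvature of a sphere bundle with small fibers}
\label{proof.of.criterion}

Here we prove Proposition \ref{criterion}. The connection $\nabla$ splits the tangent space of $S(E)$ at a point $q$ into a horizontal space and the vertical space $q^\perp$. For small $r>0$, we define a metric $g_r$ by declaring these spaces to be orthogonal, lifting $g$ to the horizontal space, and putting
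\[g_r(V,V) = r^2 \, |V|^2 - \frac{r^4}{2} \, k(q \wedge V)\]
for $V \in q^\perp$. The projection to $(\Sigma,g)$ is a Riemannian submersion, and $q \mapsto -q$ is an isometry. Let $R$ be the curvature tensor of $g_r$, with the sign for which $R(a,b,a,b)$ is the sectional curvature of an orthonormal pair.

\begin{lemma}
\label{components}
On horizontal and vertical $g_r$-unit vectors, the components of $R$ with exactly one or exactly three vertical entries are $O(r)$, and those with exactly two vertical entries are $O(1)$. If $X,Y$ are horizontal, $U,V$ are vertical, and the four vectors are $g_r$-orthonormal, then
\begin{align*}
R(X,Y,X,Y) &= K + O(r^2), \\
R(U,V,U,V) &= r^{-2} + O(1), \\
R(X,Y,X,V) &= \pm \frac{r}{2} \, F' + O(r^3), \\
R(X,V,X,V) &= \frac{r^2}{4} \, (F^2 + k'') + O(r^4).
\end{align*}
Here $F$, $F'$, and $k''$ are evaluated at $(X,B)$, where $B = q \wedge rV$ has length $1+O(r^2)$.
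\end{lemma}

\textbf{Proof.}
Let $D$ be the Levi-Civita connection of $g_r$, and let $\mathcal{A}$ and $\mathcal{T}$ be O'Neill's tensors. We may assume that $Y=JX$. Then $\mathcal{A}_X Y = -\frac{1}{2} \, R^\nabla(X,Y) q$. Moreover, $g_r(\mathcal{T}_V V,X) = -\frac{1}{2} \, (\mathcal{L}_X g_r)(V,V)$, where $X$ is extended as a horizontal lift. Since the flow of a horizontal lift is parallel transport in $E$, we obtain
\begin{equation}
\label{A.and.T}
g_r(\mathcal{A}_X Y,V) = -\frac{r}{2} \, F + O(r^3), \qquad g_r(\mathcal{T}_V V,X) = \frac{r^2}{4} \, k'.
\end{equation}
We work in local $g_r$-orthonormal frames whose horizontal members are lifts from $\Sigma$ and whose vertical members are $r^{-1}$ times vector fields which are smooth up to $r=0$. In such a frame, the components of $r^{-1} \mathcal{A}$ and $r^{-2} \mathcal{T}$ are smooth up to $r=0$. By Koszul's formula, the connection coefficients are $O(1)$ for differentiation in a horizontal direction and $O(r^{-1})$ for differentiation in a vertical direction. Thus,
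\[D_X \mathcal{A} = O(r), \quad D_U \mathcal{A} = O(1), \quad D_X \mathcal{T} = O(r^2), \quad D_U \mathcal{T} = O(r).\]
We now apply O'Neill's equations \cite{ONeill} (see also \cite[Theorem 9.28]{Besse}). Up to terms which are quadratic in $\mathcal{A}$ and $\mathcal{T}$, they express the components of $R$ with one vertical entry through $D_X \mathcal{A}$, those with two through $D_X \mathcal{T}$ and $D_U \mathcal{A}$, and those with three through $D_U \mathcal{T}$. This gives the first assertion. Up to terms of the same kind, the purely horizontal and purely vertical components are those of the base and of the fiber. This gives the first two formulae. Finally,
\begin{align*}
R(X,Y,X,V) &= \pm g_r((D_X \mathcal{A})_X Y,V) + O(|\mathcal{A}| \, |\mathcal{T}|), \\
R(X,V,X,V) &= g_r((D_X \mathcal{T})_V V,X) + |\mathcal{A}_X V|_{g_r}^2 - |\mathcal{T}_V X|_{g_r}^2.
\end{align*}
Along the horizontal geodesic tangent to $X$, we extend $Y$ as $JX$, and we extend $V$ by parallel transport in $E$. Then $D_X Y$ is vertical, and the vertical part of $D_X V$ is $\mathcal{T}_V X = O(r^2)$. Differentiating (\ref{A.and.T}) along this geodesic gives
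\begin{align*}
g_r((D_X \mathcal{A})_X Y,V) &= -\frac{r}{2} \, F' + O(r^3), \\
g_r((D_X \mathcal{T})_V V,X) &= \frac{r^2}{4} \, k'' + O(r^4).
\end{align*}
Since $\Sigma$ is two-dimensional, $|\mathcal{A}_X V|_{g_r}^2 = g_r(\mathcal{A}_X Y,V)^2$. This proves Lemma \ref{components}. \\

\textbf{Proof of Proposition \ref{criterion}.}
Consider a two-plane tangent to $S(E)$. We diagonalize the squared length of the horizontal projection on this plane. This gives a $g_r$-orthonormal basis of the form
\[a_1 X + b_1 U, \qquad a_2 Y + b_2 V,\]
where $X,Y,U,V$ are as in Lemma \ref{components}, $a_1 \geq a_2 \geq 0$, and $b_2 \geq b_1 \geq 0$. The wedge product of these two vectors is
\[s_1 \, X \wedge Y + s_2 \, X \wedge V + s_3 \, U \wedge V + s_4 \, U \wedge Y,\]
where $s_1 = a_1 a_2$, $s_2 = a_1 b_2$, $s_3 = b_1 b_2$, and $s_4 = b_1 a_2$. Note that $s_2 s_4 = s_1 s_3$ and $s_4 \leq s_2$. We define $\rho>0$ by $\rho^2 = s_1^2 + r^2 s_2^2 + r^{-2} s_3^2$. Then
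\[s_4^2 \leq s_2 s_4 = s_1 s_3 \leq r\rho^2, \qquad s_2 s_3 \leq \rho^2, \qquad s_3 \leq r\rho.\]
By Lemma \ref{components}, the sectional curvature of the plane equals
\[K \, s_1^2 \pm F' \, s_1 \, (rs_2) + \frac{1}{4} \, (F^2+k'') \, (rs_2)^2 + r^{-2} s_3^2\]
up to an error which is bounded by a constant multiple of
\begin{align*}
&r^2 s_1^2 + r^3 s_1 s_2 + r^4 s_2^2 + s_3^2 + s_1 s_3 + s_2 s_4 + s_4^2 \\
&+ r \, (s_2 s_3 + s_1 s_4 + s_3 s_4).
\end{align*}
This error is $O(r\rho^2)$. The inequality (\ref{Tapp.inequality}) says that the first three terms of the main expression form a positive definite quadratic form in $(s_1,rs_2)$. By compactness, it is uniformly positive definite for decomposable $B$ with $\frac{1}{2} \leq |B| \leq 2$. Therefore, the sectional curvature is at least $(c-Cr) \, \rho^2$, where $c,C>0$ are independent of $r$ and of the plane. It is positive if $r$ is sufficiently small. This proves Proposition \ref{criterion}. \\

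\end{document}
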